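\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\val}{\mathrm{val}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\\}

\title{An Almost-Linear-Time Algorithm for\\ Mader's Disjoint Paths in General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Mader's problem of packing as many vertex-disjoint paths as possible between terminals of different colours in an undirected graph. It contains non-bipartite matching, Menger's problem, and the integral multiterminal flow problem with unit capacities. We solve it deterministically in $m^{1+o(1)}$ time on every graph with $n$ vertices and $m$ edges. The best earlier bounds known to us are $O(n^\omega)$ with randomization and $O(mn|T|)$ without, where $T$ is the set of terminals. For edge-disjoint $T$-paths, we obtain a maximum packing together with a minimum cut-system in $m^{1+o(1)}$ time, improving on $O(m^2)$. We represent a family of packings by a bipartite transportation network in which the colour constraints reduce to Hall's condition, and we keep two fractional flows in this network. The first decides between augmenting and shrinking a blossom. The second decides where the search may grow, and proves that the packing is nearly maximum when growth stops.
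\end{abstract}

\section{Introduction}

Menger's theorem on disjoint paths and the Tutte--Berge formula on matchings have a common generalization, due to Mader~\cite{MaderH}. We are given an undirected graph with a set $T$ of coloured terminals, and we look for the largest number of vertex-disjoint paths that each join two terminals of different colours. This is \emph{Mader's $\cS$-path problem}. With two colours it is a maximum flow problem. When every vertex is a terminal with a colour of its own, it is the maximum matching problem.

The edge-disjoint version~\cite{MaderA} is the \emph{$T$-path problem}, the unit-capacity case of the \emph{integral multiterminal flow problem}. Xiao and Nagamochi~\cite{XN} solved the latter on trees in linear time and asked for fast algorithms on wider classes of graphs.

On general graphs, Lov\'asz~\cite{Lovasz} solved the $\cS$-path problem in polynomial time through matroid matching, and Schrijver~\cite{Schrijver} gave a linear representation. This approach leads to the randomized $O(n^\omega)$-time algorithm of Cheung, Lau and Leung~\cite{CLL}, where $\omega$ is the matrix multiplication exponent, and to the deterministic $O(mn|T|)$-time algorithm of Iwata and Kinoshita~\cite{IK}. Direct combinatorial algorithms were given by Chudnovsky, Cunningham and Geelen~\cite{CCG} and by Pap~\cite{Pap}. Iwata and Yokoi~\cite{IY} solved the $T$-path problem in $O(m^2)$ time.

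The two classical special cases can now be solved much faster. Maximum flow takes almost-linear time~\cite{CKLPPS,Brand}. A recent preprint of OpenAI~\cite{OpenAI} gives a randomized almost-linear-time algorithm for matching; see also the $n^{2+o(1)}$-time algorithm of Li, Li and Zhang~\cite{LLZ}. These results do not cover Mader's problem, even with three colours. A path has to remember the colour it started from, and we know of no reduction of small size that lets a matching do so.

In this paper, we give a deterministic $m^{1+o(1)}$-time algorithm for the $\cS$-path problem and for the $T$-path problem in general graphs, with any number of terminals and colours (Theorem~\ref{th:main} and Corollary~\ref{cor:edge}).

The closest earlier algorithm is that of~\cite{OpenAI}. We use none of its theorems, but several ideas below appear there for matchings. It assigns vertices fractionally to odd blocks under a barrier function, limits growth by reserving capacity in proportion to size, and contracts minimal tight sets. It also explores a node in a local flow computation only after the node has absorbed enough flow. Our blossoms are a form of the critical components of~\cite{Edmonds,SS,CCG,Pap}. The main new ingredient is a representation of colours by slots of a bipartite network that remains valid under shrinking and deletion. We also handle long paths and large degrees without reading them, and we control the whole search by two flows, with no randomization.

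Section~\ref{sec:pre} fixes notation and states the results we rely on. Section~\ref{sec:conf} introduces configurations, which are the states of our search, and Section~\ref{sec:basic} proves their combinatorial properties. Section~\ref{sec:flows} develops the tools on fractional flows. Section~\ref{sec:main} shows that one phase of the search halves the distance to the optimum. Section~\ref{sec:alg} describes the whole algorithm and bounds its running time, and Section~\ref{sec:concl} lists remaining questions.

\section{Preliminaries}\label{sec:pre}

This section defines the problems and the auxiliary networks, and recalls two known theorems.

\head{Graphs and Instances}
An instance is a graph $G=(V,E)$ with $n$ vertices and $m$ edges, and a set $T\subseteq V$ of terminals, each with a colour. We assume that no vertex is isolated, so $n\le 2m$. An \emph{$\cS$-path} joins two terminals of different colours and contains no other terminal. A \emph{packing} is a set of vertex-disjoint $\cS$-paths, and $\nu$ is the maximum size of a packing.

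We attach a new leaf to each terminal and make the leaf a terminal in its place. This does not change $\nu$, since every path between terminals of different colours contains an $\cS$-path. So from now on every terminal is a leaf.

\head{Multiflows and Cut-Systems}
Let $c$ be a positive integer capacity on the edges of a graph with a terminal set $T$. An \emph{integral multiflow} is a family of paths, each joining two distinct terminals, that uses each edge $e$ at most $c(e)$ times. Write $c(X)$ for the capacity of the edges leaving a vertex set $X$. A \emph{cut-system} is a family of disjoint sets $X_t$, $t\in T$, with $X_t\cap T=\{t\}$. Its value is $\frac12(\sum_t c(X_t)-o)$, where $o$ counts the components $W$ of $G-\bigcup_t X_t$ with $c(W)$ odd.

\begin{theorem}[Mader~\cite{MaderA}]
The maximum size of an integral multiflow equals the minimum value of a cut-system.
\end{theorem}

For a multigraph with unit capacities, the search procedure of Iwata and Yokoi~\cite{IY} turns a maximum integral multiflow into a minimum cut-system in linear time.

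\head{Networks}
A \emph{network} is a bipartite digraph whose arcs go from \emph{suppliers} to \emph{consumers}, with a \emph{balance} $b(v)$ at each node. Parallel arcs are allowed. Nodes and arcs are its \emph{elements}. A function on nodes is extended to node sets by summation. A node set $U$ is \emph{closed} if no arc enters it, and $\|U\|$ counts the nodes of $U$ and the arcs incident to them.

A \emph{flow} consists of nonnegative variables $x_a$ for the arcs and $y_v,z_v$ for the nodes such that
\[ b(v)+z_v+\sum_{a\text{ enters }v}x_a=y_v+\sum_{a\text{ leaves }v}x_a\qquad\text{for every node }v. \]
We say that $v$ \emph{discards} $y_v$ and \emph{borrows} $z_v$. Summing over a closed set $U$ gives
\begin{equation}\label{eq:out}
\out(U):=y(U)+\sum_{a\text{ leaves }U}x_a=b(U)+z(U).
\end{equation}
In particular, $-z(U)\le b(U)\le\out(U)$.

Suppose that suppliers have positive integer balances and consumers have balance $-1$. An \emph{assignment} in a closed set $U$ is a set of arcs inside $U$ that meets each consumer at most once and each supplier $Q$ at most $b(Q)$ times. Let $\alpha(U)$ be the unused supply and $\beta(U)$ the number of unassigned consumers in a maximum assignment. By the deficiency form of Hall's theorem, $\beta(U)=-b(U')$ for some closed $U'\subseteq U$. Hence, for every flow,
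\begin{equation}\label{eq:ab}
\alpha(U)-\beta(U)=b(U),\qquad \beta(U)\le z(U),\qquad \alpha(U)\le\out(U).
\end{equation}
Maximum assignments and minimum cuts can be computed deterministically in almost-linear time~\cite{Brand}.

\head{Minimum-Ratio Cycles}
We use the following data structure as a black box. Circulations may take either sign on an arc, and $\|\Delta\|_\ell=\sum_a\ell_a|\Delta_a|$.

\begin{theorem}[Chen, Kyng, Liu, Meierhans and Probst Gutenberg~\cite{CKLMP}]\label{th:solver}
There are $\kappa=N^{-o(1)}\le1$ and a deterministic data structure with the following properties, where $\varepsilon=\kappa/100$. It stores a digraph with at most $N$ nodes and arcs. Each arc has a value $f_a$, a length $\ell_a>0$ and a gradient $g_a$, where $\ell_a,1/\ell_a,|g_a|\le N^{O(1)}$. It supports inserting an arc, deleting an arc, reading a value, and making a \emph{step}. A step either
\begin{enumerate}
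\item[\rm(i)] certifies that $g\cdot\Delta\ge-\|\Delta\|_\ell/100$ for every circulation $\Delta$, or
\item[\rm(ii)] adds to $f$ a circulation $\Delta$ with $g\cdot\Delta=-\kappa\varepsilon$ and $\|\Delta\|_\ell\le\varepsilon$, and reports a set of arcs, so that $\ell_af_a$ never changes by more than $\varepsilon$ without $a$ being reported.
\end{enumerate}
Any $t$ operations take $(N+t)N^{o(1)}$ time, and any $t$ steps report $tN^{o(1)}$ arcs in total.
\end{theorem}

This is the solver of \cite[Definition~3.7]{CKLMP}, which is built on the fully dynamic cycle structure of \cite[Theorem~3.5]{CKLMP}. Deletion and reading come with that construction. The cycle structure accepts deletions, and the values are kept in dynamic trees with $N^{o(1)}$ copies of each arc, so a value is a sum of point queries (see also \cite[Section~4.2.1]{Cui}). As in~\cite{CKLMP}, numbers are kept to polylogarithmic precision. Rounding the amount sent around a cycle preserves conservation, and our estimates have constant slack.

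\section{Configurations}\label{sec:conf}

This section defines the state of the search and the operations that extend it. Informally, a configuration consists of pieces of paths, together with a network that records how the pieces may be joined.

\head{Seeds and Slots}
A \emph{configuration} partitions $V$ into \emph{blossoms}, \emph{dormant paths}, single vertices called \emph{junctions}, and \emph{free} vertices. Some non-terminal vertices own \emph{slots}. A slot is a request for a path to arrive at its owner. It either has a colour or is one of two \emph{twins} with the same owner.

A junction owns at least two slots, no two of which have the same colour. Every other owner is a \emph{port}. A port owns exactly one slot, which has a colour, and the port has that colour too. Terminals and ports are called \emph{seeds}. A \emph{link} is a path that joins two seeds of different colours and contains no other seed. Every dormant path is a link, and every seed lies in a blossom or on a dormant path.

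\head{Blossoms}
Let $K$ be a blossom and $v\in K$. An \emph{outlet of $K$ at $v$} is a family of disjoint paths in $G[K]$ that covers all seeds of $K$ and consists of links and one further path, the \emph{stem}. The stem goes from a seed to $v$, contains no other seed, and may be a single vertex. The colour of its seed is the colour of the outlet.

A vertex of a blossom may have a colour, may be \emph{mixed}, or both. Seeds are not mixed. We require:
\begin{itemize}
\item[(B1)] If $v$ has colour $r$, then $K$ has an outlet of colour $r$ at $v$.
\item[(B2)] If $v$ is mixed, then for every colour $r$, $K$ has an outlet at $v$ whose colour is not $r$.
\end{itemize}
There are two kinds of blossoms. A \emph{run} is a path that starts at its only seed; all its vertices have the colour of the seed, and none is mixed. A run is \emph{long} if it has at least two vertices. In a \emph{compound} blossom, every vertex is a seed or is mixed. Since it has an outlet, every blossom contains an odd number of seeds.

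\head{The Network of a Configuration}
A configuration includes a network $H$. Its consumers are the slots, with balance $-1$. Each blossom is a supplier of balance $1$. Each junction with $d\ge3$ slots has a \emph{hub}, a supplier of balance $d-2$ with one arc to each of these slots. A junction thus asks blossoms to serve any two of its slots.

An arc from a blossom $K$ to a slot with owner $w$ has a \emph{witness} $u\in K$, where $u=w$ or $uw\in E$. If the slot has a colour, then $u$ has that colour. If the slot is a twin, then $u$ is mixed. We require three more things.
\begin{itemize}
\item For each port $w$ in a blossom $K$, there is a \emph{self arc} from $K$ to the slot of $w$, witnessed by $w$.
\item Apart from a self arc, a long run has at most one arc, witnessed by its last vertex.
\item Twins have the same in-neighbours.
\end{itemize}
A set is \emph{twin-closed} if it contains both or neither of each pair of twins. For a set $S$ of slots, $N(S)$ is the set of its in-neighbours, and $\vol(S)$ is $|S|$ plus the number of arcs entering $S$. The \emph{value} of the configuration is
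\[ \val=\tfrac12\bigl(|T|-b(H)\bigr). \]

A packing $\cP$ gives a configuration of value $|\cP|$ without slots: its paths are dormant, and each uncovered terminal is a one-vertex run. Conversely, if there are no slots and all blossoms are single vertices, then the dormant paths form a packing of size $\val$.

\head{Tasks}
Let $uv\in E$, where $u$ lies in a blossom $K$ that is not a long run. The ordered pair $(u,v)$ may be \emph{marked} only if one of the following holds.
\begin{itemize}
\item[(S1)] $v\in K$.
\item[(S2)] $u$ is a seed, and $v$ is a terminal of the same colour or owns a slot of that colour to which $K$ has an arc.
\item[(S3)] $K$ has arcs to a pair of twins owned by $v$.
\end{itemize}
Each unmarked pair is a \emph{task} of $K$. A long run has one task, which we identify with its last vertex. A blossom is \emph{pending} if it has a task.

\head{Growing a Configuration}
We use two operations on paths.

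To \emph{split} a run before a vertex $v$ other than its first, cut it into a prefix and a suffix that starts at $v$. Both are runs, and $v$ becomes a port of their colour. The prefix takes the old self arc, if any, and gets an arc to the slot of $v$. The suffix takes the other old arc, if any, and gets a self arc.

Let $v$ be a non-terminal vertex on a dormant path with an end $p\ne v$. To \emph{advance from $p$ to $v$}, turn the subpath from $p$ to the predecessor of $v$ into a run, with a self arc if $p$ is a port. Give $v$ a new slot of the colour of $p$, with an arc from this run. The rest of the path stays dormant, unless $v$ is its other end, in which case $v$ becomes a junction with two slots.

The task of a long run is executed by splitting it before its last vertex. For a task $(u,v)$ of $K$, the vertex $u$ is either mixed or a seed of some colour $r$. To \emph{connect} to a slot means to add an arc to it from $K$ with witness $u$. We apply the first rule that fits and then mark $(u,v)$.
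\begin{itemize}
\item[(R1)] If $v\in K$, or if $u$ is a seed and $v$ is a terminal of colour $r$, do nothing.
\item[(R2)] Let $v$ be free. If $u$ is mixed, add $v$ to $K$ as a mixed vertex; its outlets are those at $u$, extended by $uv$. Otherwise make $v$ a port of colour $r$ and a one-vertex run, and connect to its slot.
\item[(R3)] Let $v$ lie on a dormant path. It is not a terminal, because terminals are leaves. If $u$ is a seed and an end $p$ has colour $r$, advance from $p$ to $v$ unless $p=v$, and connect to the slot of colour $r$ at $v$. Otherwise advance to $v$ from each end other than $v$. This makes $v$ a junction; continue with (R4).
\item[(R4)] Let $v$ be a junction. If $u$ is a seed, connect to the slot of colour $r$ at $v$, creating it if necessary. If $u$ is mixed, create a pair of twins at $v$ and connect to both. Create or update the hub accordingly.
\item[(R5)] Let $v$ lie in another blossom. If that blossom is a run, split it at most twice so that $v$ forms a run by itself. If $u$ and $v$ are now seeds of the same colour, connect to the slot of $v$. Otherwise $uv$ is a \emph{conflict}.
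\end{itemize}
Conflicts are resolved in Section~\ref{sec:main}. Apart from that, these rules create $O(1)$ elements of $H$, preserve all requirements, and leave the value unchanged.

\section{Basic Properties of Configurations}\label{sec:basic}

This section gives an upper bound on $\nu$ and shows how to remove or contract a part of $H$. The first lemma is the easy direction of Mader's theorem in our terms.

\begin{lemma}\label{lem:bound}
If a closed set $X$ of $H$ contains all pending blossoms, then $\nu\le\val+b(X)/2$.
\end{lemma}
\begin{proof}
Let $Y$ be the complement of $X$, let $\cY$ be the set of blossoms in $Y$, and let $\Gamma$ be the set of slots with an arc from $\cY$. No arc leaves $Y$, so $\Gamma\subseteq Y$. Let $A$ and $D$ be the sets of vertices that own exactly one and at least two slots of $\Gamma$, respectively. If a hub lies in $Y$, then so do all its slots, and together they have balance $-2$. Hence
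\[ b(Y)\le|\cY|-|A|-2|D|. \]
The set $\Gamma$ is twin-closed, so we can give each vertex of $A$ the colour of its slot in $\Gamma$. Put $W=A\cup T$, and let $K\in\cY$. Because of the self arcs, $K\cap W$ is the set of seeds of $K$, which has odd size. All pairs of $K$ are marked. So an edge leaving $K$ either ends in $D$ or joins two vertices of $W$ of the same colour.

Take a maximum packing. From each path that avoids $D$, choose a subpath with ends in $W$ of different colours and no inner vertex in $W$. Such a subpath uses no edge leaving a blossom of $\cY$. By parity, each $K\in\cY$ contains a vertex of $W$ that is not an end of a chosen subpath. Therefore
\[ 2\nu\le 2|D|+|A|+|T|-|\cY|\le|T|-b(Y)=2\,\val+b(X).\qedhere \]
\end{proof}

\head{Assembling Paths}
Let $U$ be closed and twin-closed. Take an assignment in $U$ in which each hub takes all of its slots in $U$ or uses all of its supply. Suppose that an outlet has been chosen for each blossom of $U$ that the assignment does not use.

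For each blossom assigned to a slot, take an outlet at the witness and extend its stem to the owner of the slot. We call this path a \emph{feeder}. If the slot has a colour, we give the feeder that colour by (B1). A junction receives at most two feeders, and at most one if one of its slots is outside $U$. By (B2), we give a feeder into a twin a colour different from that of the other feeder of the junction, or of its only slot outside $U$.

Consider the seeds in the blossoms of $U$ and on the dormant paths with a slot in $U$. Each of them starts one stem or ends one link, and receives at most one feeder, which has its own colour. Start at an end of a link, or at the seed of a stem that does not feed a port, and walk backwards along feeders as far as possible. No seed starts two stems, so these walks do not repeat a vertex and are mutually disjoint. Each walk keeps its colour and stops at a seed without a feeder. Walking forwards shows that every seed without a feeder is reached.

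To \emph{assemble} is to extend these links and stems by the walks, to join two feeders that meet at a junction, and to throw away the remaining feeders, which form cycles. The result is a family of disjoint paths in which every seed without a feeder is an end.

\begin{lemma}\label{lem:dissolve}
A closed and twin-closed set $U$ can be \emph{dissolved} as follows, where $\alpha=\alpha(U)$ and $\beta=\beta(U)$. The set $U$ is deleted from $H$, and suppliers of total balance at most $\alpha+\beta$ are added, with at most $4(\alpha+\beta)$ elements. The result is a configuration whose value is smaller by at most $\beta$. If $\alpha=\beta=0$, every vertex of a blossom in $U$ becomes free or dormant.
\end{lemma}
\begin{proof}
Take a maximum assignment in $U$. While a hub has unused supply and one of its slots in $U$ is assigned elsewhere, give that slot to the hub. Consider a junction with $d$ slots, $j$ of them in $U$.
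\begin{itemize}
\item If $j\le d-2$, it has no feeder and stays a junction with $d-j$ slots. If its hub is in $U$ and $d-j\ge3$, it gets a new hub, whose balance is the unused supply of the old one.
\item If $j=d-1$, it becomes the port of its remaining slot, which is not a twin.
\item If $j=d$, it ceases to be an owner.
\end{itemize}
Give each unused blossom any outlet, and assemble. Call a seed involved in the assembly \emph{surviving} if it is a terminal or a port, old or new, whose slot is not in $U$. Each surviving seed is an end of an assembled path; for a new port without a feeder we take the trivial path.

A path between two surviving seeds is a link, and we make it dormant. Any other path from a surviving seed ends at the end of the stem of an unused blossom, or at the owner of an unassigned slot. In that case we make the seed a one-vertex run. Different paths have different causes, so the new runs and hubs have total balance at most $\alpha+\beta$. A new run has at most two elements, and a new hub of balance $h$ has $h+3\le4h$. All other vertices involved become free.

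The balance of $H$ grows by at most $-b(U)+\alpha+\beta=2\beta$. Blossoms outside $U$ have no arc into $U$, so their marks stay valid.
\end{proof}

\head{Conflicts}
Let $uv$ be a conflict between blossoms $K\ni u$ and $K'\ni v$. Neither is a long run. By (B1) and (B2), they have outlets of different colours at $u$ and $v$. The edge $uv$ joins the two stems into a link, and we obtain links that cover all seeds of $K\cup K'$. To \emph{augment} is to make these links dormant, free the other vertices of $K\cup K'$, and delete $K$ and $K'$ from $H$. This raises the value by one.

An \emph{obstacle} is a set $S$ of slots with $b(N(S)\setminus\{K,K'\})<|S|$. It violates Hall's condition once we augment. An inclusion-minimal obstacle has $b(N(S)\setminus\{K,K'\})=|S|-1$. We call a minimal obstacle \emph{shrinkable} if it is twin-closed and $b(N(S'))>|S'|$ for all nonempty $S'\subseteq S$. In that case $K,K'\in N(S)$ and $b(N(S))=|S|+1$.

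\begin{lemma}\label{lem:shrink}
If $S$ is shrinkable, then the blossoms of $N(S)$ and the owners of $S$ can be absorbed into one compound blossom $K^*$, giving a configuration of the same value. This takes at most one advance for each slot of $S$ on a dormant path. Then $S\cup N(S)$ is contracted to the node $K^*$, and at most one arc is added for each junction that becomes a port.
\end{lemma}
\begin{proof}
For each dormant path with exactly one end whose slot is in $S$, advance to that end from the other. This changes neither $S$ nor $N(S)$. By Hall's theorem there are the following assignments, each using all supply available to it.
\begin{itemize}
\item[(M1)] For each blossom $Q\in N(S)$, an assignment of all of $S$ to $N(S)\setminus\{Q\}$.
\item[(M2)] For each $\sigma\in S$, an assignment of all of $S\setminus\{\sigma\}$ to $N(S)\setminus\{K,K'\}$.
\end{itemize}
Let a junction with $d$ slots have a slot $\sigma\in S$. By (M2), it has $d-2$ further slots in $S$, so at most one of its slots is outside $S$. Call it \emph{partial} if there is such a slot and \emph{full} otherwise. A partial junction becomes the port of that slot, which is not a twin. The arc from its hub to that slot becomes its self arc; if it has no hub, we add the self arc.

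Let $K^*$ consist of the blossoms of $N(S)$, and of the junctions and dormant paths with a slot in $S$. These dormant paths have slots of $S$ at both ends. The seeds of $K^*$ are the partial junctions and the old seeds without a slot in $S$. All its other vertices are declared mixed. Vertices of old blossoms keep their colours, so all witnesses stay valid. We unmark the pairs $(w,\cdot)$ of each port $w$ that becomes mixed. Any other mark that relied on a slot of $S$ now satisfies (S1). It remains to find the outlets.

Take any outlet of a blossom $Q\in N(S)$ and assemble it with (M1). Every full junction gets two feeders, and every partial junction gets one. The result is an outlet of $K^*$ at the same vertex and with the same colour. This proves (B1) for the old coloured vertices and (B2) for the old mixed ones.

For the other cases, cover the seeds of $K\cup K'$ by links using $uv$, and assemble with (M2) for a suitable slot $\sigma$. Let $w$ be its owner.
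\begin{itemize}
\item Let $w$ be a partial junction. It gets no feeder, and we obtain an outlet whose stem is $w$ alone. This is (B1) for $w$.
\item Let $w$ be a full junction, and let $r$ be a colour to avoid. Choose for $\sigma$ its slot of colour $r$ if there is one, and any of its slots otherwise. Then $w$ gets exactly one feeder. It enters a slot of another colour or a twin, so its colour can be taken different from $r$. This feeder extends to the stem of an outlet at $w$.
\item Let $w$ be a port of colour $r$. We obtain links that cover $w$ and the seeds of $K^*$. Read the link at $w$ from its other end. It is the stem of an outlet at $w$ whose colour is not $r$. If $w$ lies in an old blossom, this outlet and (B1) give (B2).
\end{itemize}

If $w$ is an end of a dormant path $P$, the stem in the last case ends with all of $P$ and has the colour of the other end of $P$. We may stop it at any vertex of $P$, and we may use either end as $w$. This gives (B2) for all vertices of $P$.

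Finally let $R\in N(S)$ be a long run. It has an arc to some $\sigma\in S$, and (M2) assigns it to another slot of $S$. Hence it has two arcs, both into $S$, and its first vertex $w$ is a port with its slot in $S$. When this slot is left out in (M2), $R$ uses the arc witnessed by its last vertex. So the stem at $w$ ends with all of $R$, traversed backwards. Stopping it early gives each vertex of $R$ an outlet of a colour other than that of $R$, which proves (B2).
\end{proof}

\section{Basic Properties of Centred Flows}\label{sec:flows}

This section concerns arbitrary networks. We keep a flow near the minimum of a potential and use it to find closed sets from which little flow leaves.

Fix $0<\mu\le1$ and a bound $N$ on the number of elements. For a flow with positive variables, let
\[ \Phi=\frac1\mu\sum_v z_v+\sum_f\psi(f),\qquad \psi(f)=\ln\frac Mf+\frac1{Mf}, \]
where $f$ ranges over all variables $x_a,y_v,z_v$. The network and the flow will also be edited from outside. Let $I$ bound the initial potential plus the sum of all increases caused by edits, and let $B$ bound $\sum_v|b(v)|$. In our applications $I$, $B$ and $1/\mu$ are polynomial in $N$. We take $M=N^{O(1)}$ at least $\max\{N,200/\mu,2(B+I)\}$, and put $\Lambda=\ln M$. The function $\psi$ is decreasing, it is positive on $(0,M]$, and $\psi(\mu)=O(\Lambda)$.

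A flow is \emph{centred} if there are prices $0<p_v<1$ such that the products
\begin{equation}\label{eq:centre}
y_v\,p_v,\qquad z_v\,(1-p_v),\qquad x_a\,(p_u-p_v)\quad\text{for }a=(u,v)
\end{equation}
all lie in $[\mu/2,2\mu]$. Prices decrease along arcs. They are used only in proofs.

\begin{lemma}\label{lem:centre}
We can maintain a flow under $t$ edits or readings of single elements, and centre it on request without increasing $\Phi$, in total time $(N+t+I)N^{o(1)}$. For each variable $f$ we keep an explicit estimate $\bar f$ with $|f-\bar f|\le\bar f/100$.
\end{lemma}
\begin{proof}
Add a root, and view $z_v$ as an arc from the root to $v$ of cost $c_a=1$, and $y_v$ as an arc from $v$ to the root. All arcs other than the $z_v$ have cost $0$. Adding a circulation preserves the flow equations. We apply Theorem~\ref{th:solver} with
\[ \ell_a=|\psi'(\bar f_a)|\ge1/\bar f_a,\qquad g_a=c_a/\mu-\ell_a. \]
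When an arc is edited or reported, we set $\bar f_a=f_a$ and reinsert it. Thus $|f_a-\bar f_a|\le\varepsilon\bar f_a$ between steps. To centre after an edit, we make steps until outcome (i) occurs.

During a step of type (ii), $f_a$ stays within $2\varepsilon\bar f_a$ of $\bar f_a$. So it stays positive, and $\partial\Phi/\partial f_a$ differs from $g_a$ by at most $5\varepsilon\ell_a$. Hence $\Phi$ drops by at least $\kappa\varepsilon-5\varepsilon^2\ge\kappa\varepsilon/2$. As long as all variables are at most $M$, all terms of $\Phi\le I$ are positive. Then every variable is at least $1/(MI)$ and at most $B+\sum_vz_v\le M/2$. By induction these bounds always hold. So the lengths are polynomially bounded, $\Phi\ge0$, and there are $IN^{o(1)}$ steps of type (ii).

In outcome (i), linear programming duality gives node potentials $\pi$, zero at the root, with $|g_a+\pi_u-\pi_v|\le\ell_a/100$ for every arc $a=(u,v)$. With $p=\mu\pi$, this reads
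\[ 0.99\,\mu\ell_a\le c_a+p_u-p_v\le1.01\,\mu\ell_a. \]
The arcs at the root give $0<p_v<1$. Thus the middle term is always below $1$, which yields $\bar f_a\ge0.99\mu$ and $1\le\ell_a\bar f_a\le1.01$. Multiplying by $f_a$ gives (\ref{eq:centre}).
\end{proof}

We use two kinds of edits repeatedly. To \emph{lift} a node $v$, add $\mu$ to $y_v$ and $z_v$. To lift an arc $a=(u,v)$, add $\mu$ to $z_u$, $x_a$ and $y_v$. Suppose that a change affects $j$ elements and yields a nonnegative flow without more borrowing. Lifting these elements makes the flow positive. In all, borrowing grows by $O(j\mu)$ and $\Phi$ grows by $O(j\Lambda)$.

Call a node \emph{rich} if $\bar y_v\ge100\mu$. A rich node \emph{pays a token} by lowering both $b(v)$ and $y_v$ by $\mu$. This raises $\Phi$ by at most $\mu|\psi'(98\mu)|\le0.02$.

\begin{lemma}\label{lem:closed}
Let the flow be centred.
\begin{enumerate}
\item[\rm(i)] Some closed set $X$ contains all nodes that are not rich and has $b(X)=O(\mu N)$.
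\item[\rm(ii)] Given $v$ with $\bar z_v\ge10\mu$, we can find a closed set $U\ni v$ with $\out(U)=O(\mu\Lambda\|U\|)$ in time $O(\|U\|\log N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) A node that is not rich has $y_v\le101\mu$, and so $p_v\ge1/202$. Choose $\theta$ uniformly from $[1/404,1/202]$. The set $X=\{v: p_v\ge\theta\}$ is closed, and each of its nodes discards $O(\mu)$. An arc $(u,v)$ leaves $X$ with probability at most $404(p_u-p_v)$, so its expected contribution to $\out(X)$ is $O(\mu)$. For some $\theta$ we get $b(X)\le\out(X)=O(\mu N)$.

(ii) We use region growing as in~\cite{GVY}. Give each arc length $\mu/\bar x_a$ forwards and $0$ backwards, and let $d$ be the distance from $v$. Each ball $U_\theta=\{u:d(u)\le\theta\}$ is closed. By (\ref{eq:centre}), $p_v\ge3/4$, and along any route the price drops by at most three times the length. So for $\theta\le1/12$, every node of $U_\theta$ has price at least $1/2$ and discards at most $4\mu$. Let
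\[ F(\theta)=\mu+\sum_{a=(u,w),\ u\in U_\theta}\min\{\mu,\ \bar x_a(\theta-d(u))\}. \]
Then $\mu\le F(\theta)\le\mu\|U_\theta\|\le\mu N$, and the right derivative of $F$ is at least the sum of $\bar x_a$ over the arcs leaving $U_\theta$. If this sum exceeded $12\Lambda\mu\|U_\theta\|$ for all $\theta\le1/12$, then $F(1/12)>\mu e^\Lambda\ge\mu N$, a contradiction. We run Dijkstra's algorithm and stop at the first ball for which it does not.
\end{proof}

Tokens also give a local algorithm for small cuts. In the next lemma, the \emph{size} of a node set is the sum of $1+\deg^+(v)$ over its nodes. The digraph is accessed by asking for an out-degree or for the next outgoing arc of a node.

\begin{lemma}\label{lem:local}
Consider a digraph with capacities in $[0,2]$, a source $\rho$ and a sink $\tau$. Call a set that contains $\rho$ and not $\tau$ a cut. Given an integer $s\ge1$, with $s^{1+o(1)}$ time and accesses we can either find a cut of size $O(s)$ and outgoing capacity at most $1.3$, or conclude that no cut of size at most $s$ has outgoing capacity at most $1.2$.
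\end{lemma}
\begin{proof}
Round the capacities up to multiples of $1/(100s)$. We build a network with its own parameters $N=O(s)$, $q=O(\log 2s)$ and $\mu=1/(100sq)$. We choose the integer $q$ so that $q/\Lambda$ exceeds a large constant, which is possible because $\Lambda=O(\log(2sq))$.

The suppliers are the nodes of the digraph found so far, and each is \emph{sealed} at first. We start with $\rho$, of balance $1.6$, all of it discarded. To \emph{open} $v$, we do the following for each arc $e=(v,w)$, of capacity $c$. Create $w$ with balance $0$ if it is new, and raise its balance by $c$. Add a consumer $e$ of balance $-c$, with arcs from $v$ and $w$ that carry $0$ and $c$. Lift the affected elements.

We repeatedly centre the flow and take a token from a rich sealed supplier, until there is none. A supplier $v\ne\tau$ is opened once it has paid $q(1+\deg^+(v))$ tokens. Let $t$ be $\mu$ times the number of tokens paid. As long as $t\le2$, the opened nodes have size at most $200s$. So the network has $O(s)$ elements, and the total borrowing is at most
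\[ \mu\Phi\le0.02\,t+O(\mu s\Lambda)\le0.05. \]
The total balance is $1.6-t$, so (\ref{eq:out}) gives $t\le1.65$. Thus $t$ never reaches $2$, and the process stops within $s^{1+o(1)}$ time by Lemma~\ref{lem:centre}. We then compute a cut of minimum capacity among those consisting of opened nodes. We return it if it exists and its capacity is at most $1.3$.

Suppose that some cut $Q$ of size at most $s$ has capacity at most $1.2$, hence at most $1.21$ after rounding. Its nodes contribute at most $\mu qs=0.01$ to $t$. The suppliers outside $Q$ and the consumers of arcs between them form a closed set, whose balance without tokens is at most $1.21$. By (\ref{eq:out}), they contribute at most $1.26$ to $t$. Thus $t\le1.27$.

Lemma~\ref{lem:closed}(i) gives a closed set $X$ that contains all sealed suppliers and whose balance without tokens is at most $t+O(\mu s)\le1.3$. A consumer lies in $X$ only if both ends of its arc do. So this balance is at least the capacity of the arcs from suppliers outside $X$ to suppliers in $X$, plus $1.6$ if $\rho\in X$. Hence $\rho\notin X$, and the suppliers outside $X$ form a cut of opened nodes with capacity at most $1.3$.
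\end{proof}

\section{Main Lemma}\label{sec:main}

This section describes and analyses one \emph{phase}. Its input is a packing $\cP$ and an integer $k$ with $\nu-|\cP|\le k$ and $1\le k\le m$. We use
\[ q=O(\log m)\ \text{ with }\ q\ge C\Lambda,\qquad \mu=\frac{k}{100\,mq},\qquad s_{\max}=\frac{c_0}{\mu}. \]
Here $c_0$ is a small constant, and $C$ is a large constant chosen after $c_0$. The constants hidden in the estimates below do not depend on $C$ until $C$ is fixed.

\head{Two Flows}
We start from the configuration of $\cP$ and keep two flows on $H$. The \emph{check flow} uses the balances $b$. The \emph{budget flow} uses balances $b'$, which equal $b$ minus $\mu$ for each token that the node has paid. Only blossoms pay tokens, and each token is credited to one of their tasks. Initially $y_v=1+\mu$ and $z_v=\mu$ in both flows. They follow the changes of $H$ in this way.
\begin{itemize}
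\item A new slot that does not come from a split receives one unit from the run created with it, or from the hub whose balance grows. Other new arcs carry nothing. The suppliers created in Lemma~\ref{lem:dissolve} discard their supply. We lift the affected elements.
\item In a split, the suffix keeps the node of the run and its tokens. Let $x$ be the flow on the old self arc, or $0$ if there is none. If $x>1$, then the run borrows at least $x-1$ and its slot discards at least $x-1$; we cancel this amount, so that $x=1$. The self arcs of the prefix and the suffix get $x$, and the arc from the prefix to the new slot gets $1-x$. We lift the affected elements.
\item When a closed set $U$ is deleted, the head of each arc leaving $U$ borrows the flow it loses. By (\ref{eq:out}), the total borrowing grows by at most the balance of $U$. So $\Phi$ grows by at most $b(U)/\mu$ for the check flow, and by at most $b'(U)/\mu$ for the budget flow.
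\item When a closed set is contracted, we add up its balances, tokens, discards and borrowings. This does not increase $\Phi$.
\end{itemize}

\head{Rounds}
We repeatedly centre the budget flow and take a token from a rich pending blossom. Once a task has $q$ tokens, we perform a \emph{round}: we execute the task and then \emph{clean up}.

To clean up, we centre the check flow and look for a node with $\bar z_v\ge10\mu$. If there is one, we take the set given by Lemma~\ref{lem:closed}(ii), add the twins of its slots, dissolve the result, and repeat. Thus between rounds the check flow satisfies
\begin{equation}\label{eq:small}
z_v\le11\mu\qquad\text{for every node }v.
\end{equation}
The phase stops after the round with the $k$th augmentation, or when the budget flow is centred and no pending blossom is rich. We then dissolve all of $H$ and return the dormant paths.

\head{Resolving a Conflict}
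When a conflict between $K$ and $K'$ arises, at most two splits have happened since (\ref{eq:small}) held. So every node borrows $O(\mu)$ in the check flow.

\begin{lemma}\label{lem:test}
For $s\le s_{\max}$, in time $sm^{o(1)}$ we can find an obstacle of volume $O(s)$ or conclude that there is none of volume at most $s$.
\end{lemma}
\begin{proof}
Call an arc of $H$ \emph{heavy} if $\bar x_a\ge1/(100s)$ in the check flow. Define a digraph on the nodes of $H$, a source $\rho$ and a sink $\tau$, with the following arcs:
\begin{itemize}
\item $(\rho,K)$, $(\rho,K')$ and the reverse of each arc of $H$, with capacity $2$;
\item each heavy arc $a$, with capacity $\bar x_a$;
\item $(v,\tau)$ for each node $v$, with capacity $\bar y_v$ plus the sum of $\bar x_a$ over the arcs out of $v$ that are not heavy.
\end{itemize}
Capacities above $2$ are lowered to $2$. We keep the arcs out of each node in a search tree ordered by $\bar x_a$, with counts and sums. An access to this digraph then takes $O(\log m)$ time.

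Let $S$ be an obstacle of volume at most $s$. The closed set $U=S\cup N(S)\cup\{K,K'\}$ has balance at most $1$, at most $s+2$ nodes, and at most $s$ inner arcs. By (\ref{eq:out}) and the choice of $c_0$, $\out(U)\le1.1$. So the cut $U\cup\{\rho\}$ has capacity at most $1.1/0.99+0.01\le1.2$. At most $120s$ heavy arcs leave it, so its size is $O(s)$. We apply Lemma~\ref{lem:local} with this size bound.

Conversely, no arc of capacity $2$ leaves a cut $U\cup\{\rho\}$ of capacity at most $1.3$. So $U$ is closed and contains $K$ and $K'$, and $b(U)\le\out(U)<2$. The slots of $U$ therefore form an obstacle, whose volume is at most the size of the cut.
\end{proof}

We run this test for $s=1,2,4,\dots\le s_{\max}$, until it finds an obstacle. If it does, we extract a minimal obstacle $S$ from it. Then $\vol(S)=\Theta(s)$, because the preceding test, if any, failed. There are three cases.

\smallskip\noindent
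\textbf{(a)} No obstacle is found. We augment. Every obstacle has volume more than $s_{\max}/2$.

\smallskip\noindent
\textbf{(b)} $S$ is not twin-closed, or $N(S)$ misses $K$ or $K'$. Let $U$ consist of $S$, the twins of its slots, and $N(S)$. Then $b(U)\le0$. Since $U$ has $O(s_{\max})$ nodes, $z(U)<1$ by the choice of $c_0$. Now (\ref{eq:ab}) gives $\beta(U)=0$, and then $\alpha(U)=b(U)=0$. In particular $U$ contains $K$ or $K'$, since otherwise $b(U)<0$. We dissolve $U$. If $K\notin U$, then the end $v\in K'$ of the conflict is now free or dormant, and we complete the task by (R2) or (R3).

\smallskip\noindent
\textbf{(c)} Otherwise $b(N(S))=|S|+1$, and $b(N(S'))\ge|S'|$ for all $S'\subseteq S$. By submodularity, the union $S_0$ of all subsets with equality has equality too. Hence $S_0\ne S$, so $S_0$ is not an obstacle, and $K,K'\notin N(S_0)$. It is twin-closed, since adding a twin does not change $N(S_0)$. We dissolve $S_0\cup N(S_0)$, for which $\alpha=\beta=0$ by Hall's theorem.

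For $S'\subseteq S\setminus S_0$, the quantity $b(N(S'))-|S'|$ in the new network equals that of $S'\cup S_0$ in the old one. The same holds with $K$ and $K'$ omitted. So $S\setminus S_0$ is shrinkable, and we apply Lemma~\ref{lem:shrink}. The pair of the task now satisfies (S1).

\smallskip
Both $S$ and $S_0$ are found by a maximum assignment and a search along alternating paths, in $s^{1+o(1)}$ time. In cases (b) and (c), all slots of $S$ and all arcs into them disappear from $H$.

\begin{lemma}\label{lem:main}
A phase has the following properties.
\begin{enumerate}
\item[\rm(i)] It performs $O(m)$ rounds, creates $O(m)$ elements of $H$, and takes $O(m\log m)$ tokens. The edits raise the potential of each flow by $O(m\log m)$ in total.
\item[\rm(ii)] It returns a packing of size at least $\nu-k/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Stop the phase at any moment before the final dissolution. Let $R$ be the number of rounds begun and $J$ the number of elements created, including the initial ones. Let $L$ be the sum of $\alpha(U)+\beta(U)$ over all dissolved sets. We prove three inequalities among these numbers.

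\smallskip\noindent\emph{Elements.}
A round creates $O(1)$ elements outside Lemmas~\ref{lem:dissolve} and~\ref{lem:shrink}. Consider an advance in Lemma~\ref{lem:shrink}, made for a slot $\sigma$ on a dormant path. This slot has no hub and no self arc, and $b(N(\{\sigma\}))\ge2$. At most one of its arcs was created by a split or an advance. So another was added by connecting in (R2)--(R5), and that arc disappears in the contraction. Hence there are $O(R)$ such advances. Junctions arise only from advances, so Lemma~\ref{lem:shrink} also adds $O(R)$ self arcs. Thus
\begin{equation}\label{eq:J}
J=O(m+R+L).
\end{equation}

\noindent\emph{Losses.}
Only clean-ups contribute to $L$. Fix a round that removes $D$ elements, by deletion or contraction, and whose clean-up dissolves $U_1,\dots,U_j$. Adding twins does not increase $\alpha$. So (\ref{eq:ab}) and Lemma~\ref{lem:closed}(ii) give $\sum_i\alpha(U_i)=O(\mu\Lambda D)$.

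Let $U^*$ be the set of nodes of $\bigcup_iU_i$ that existed when the clean-up began. It was closed at that time. Dissolving adds only suppliers, so $\sum_ib(U_i)\ge b(U^*)$. We bound the borrowing of $U^*$ in the check flow at the start of the clean-up.

The round starts with (\ref{eq:small}). It then makes $O(D+1)$ lifts. Deleting a set of balance $0$ in case (b) or (c), or contracting a set, passes on at most the borrowing of the removed nodes. An augmentation passes on at most $2+O(\mu)$. Hence
\[ b(U^*)\ge-z(U^*)\ge-O(\mu(D+1)), \]
with a further term $-2$ if the round augments. Suppose that it augments and $b(U^*)<0$. Then the slots of $U^*$ formed an obstacle, of volume more than $s_{\max}/2$. All of this volume is removed in the round, so $2=O(\mu D)$. Thus the displayed bound on $b(U^*)$ holds in every case.

Since $\beta(U_i)=\alpha(U_i)-b(U_i)$, the round contributes $O(\mu\Lambda(D+1))$ to $L$. Summing over the rounds,
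\begin{equation}\label{eq:L}
L=O(\mu\Lambda(J+R)).
\end{equation}

\noindent\emph{Tokens.}
Let $P$ be the number of tokens paid, and $h$ the number of those that belong to blossoms still in $H$. Consider a vertex from the time it enters a blossom until its blossom is deleted. It has at most one task as the last vertex of a long run. It has at most two tasks for each incident edge, one as a seed and one as a mixed vertex. A task takes at most $q$ tokens, since its round either completes it or deletes its blossom. Hence
\begin{equation}\label{eq:h}
h\le q(n+4m)\le6qm.
\end{equation}
Let $\Psi$ be the potential of the budget flow minus $h$. Then $\Psi\ge-6qm$, and each token lowers $\Psi$ by at least $0.98$.

Deleting a closed set $U$ with $h_U$ tokens changes the potential by at most $b'(U)/\mu=b(U)/\mu-h_U$, and lowers $h$ by $h_U$. So it raises $\Psi$ by at most $b(U)/\mu$, however many tokens disappear. Here $b(U)=2$ for an augmentation, and $b(U)\le\alpha(U)$ for a dissolved set. The initial value and all other edits account for $O(J\Lambda)$. Therefore
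\begin{equation}\label{eq:P}
0.98\,qR\le0.98\,P\le6qm+\frac{2k+L}{\mu}+O(J\Lambda)=206\,qm+O(\Lambda(J+R)).
\end{equation}

We have $\mu\le1/q$ and $q\ge C\Lambda$. So (\ref{eq:J}), (\ref{eq:L}) and (\ref{eq:P}) give
\[ J+R\le O(m)+O((J+R)/C). \]
For large $C$, this yields $J+R=O(m)$ and $P=O(qm)$. The total increase of each potential is $O(P+(k+L)/\mu+J\Lambda)=O(qm)$. These bounds hold at every moment, so the parameters $N=O(m)$ and $M=m^{O(1)}$ of Section~\ref{sec:flows} can be fixed in advance. Each dissolution in a clean-up removes an element, so the phase terminates.

\smallskip\noindent
(ii) By (i), both $L$ and $\mu J$ are $O(k/C)$. If the phase makes $k$ augmentations, then Lemma~\ref{lem:dissolve} gives $\val\ge|\cP|+k-L\ge\nu-O(k/C)$.

Otherwise no pending blossom is rich at the end. Lemma~\ref{lem:closed}(i), applied to the budget flow, gives a closed set $X$ that contains all pending blossoms. By (\ref{eq:h}),
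\[ b(X)\le b'(X)+\mu h\le O(k/C)+0.06\,k. \]
Lemma~\ref{lem:bound} now gives $\val\ge\nu-0.03\,k-O(k/C)$.

By (\ref{eq:ab}) and (\ref{eq:small}), dissolving all of $H$ lowers the value by at most $11\mu J=O(k/C)$. It leaves no slots and only one-vertex blossoms. So for large $C$ the dormant paths form a packing of size at least $\nu-k/2$.
\end{proof}

\section{Algorithm Description}\label{sec:alg}

This section puts the phases together and accounts for their running time. The whole algorithm is as follows. By Lemma~\ref{lem:main}(ii), $\nu-|\cP|\le k$ holds at every test of the outer loop, so the output is maximum.

\begin{algorithm}[ht]
\caption{\textsc{PackPaths}}
\begin{algorithmic}
\REQUIRE A graph $G$ whose coloured terminals are leaves.
\ENSURE A maximum packing $\cP$.
\STATE $\cP:=\emptyset$; $k:=m$
\WHILE{$k\ge1$}
\STATE Set up the configuration of $\cP$ and both flows; centre the budget flow
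\WHILE{a pending blossom is rich and this phase has made fewer than $k$ augmentations}
\STATE Take a token from this blossom for its first task
\IF{the task has $q$ tokens}
\STATE Execute it, resolving a conflict by (a), (b) or (c)
\STATE Clean up
\ENDIF
\STATE Centre the budget flow
\ENDWHILE
\STATE Dissolve $H$; let $\cP$ be the set of dormant paths; $k:=\lfloor k/2\rfloor$
\ENDWHILE
\end{algorithmic}
\end{algorithm}

There are $O(\log m)$ phases. We show that each takes $m^{1+o(1)}$ time.

\head{Flows and Tests}
In a contraction we keep the node at which the most arcs have ever been created, counting the nodes already merged into it, and move the other outgoing arcs to it. Each arc is moved $O(\log m)$ times. By Lemma~\ref{lem:main}(i) there are thus $O(m\log m)$ edits, and Lemma~\ref{lem:centre} maintains both flows in $m^{1+o(1)}$ time. Whenever an estimate changes, we update the search trees of Lemma~\ref{lem:test}, the list of rich pending blossoms, and the list of nodes with $\bar z_v\ge10\mu$.

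The tests for a conflict take $s_{\max}m^{o(1)}$ time in case (a). This case occurs at most $k$ times, and $ks_{\max}=O(m\log m)$. In cases (b) and (c) they take $\vol(S)\,m^{o(1)}$ time, which we charge to the removed elements. The same charge covers region growing and the assignment in each dissolution.

\head{Paths and Blossoms}
Runs and dormant paths are stored in balanced trees that support splitting, concatenation and reversal in $O(\log m)$ time. So a split or an advance does not read its path.

A compound blossom is stored as the tree of its history. The leaves are runs. An inner node is either an addition by (R2) or an application of Lemma~\ref{lem:shrink}. In the second case it records the conflict, the subnetwork on $S\cup N(S)$ with its witnesses, and the absorbed junctions and dormant paths. A union-find structure on the stored paths and vertices identifies the blossom of a vertex. A vertex is mixed exactly when it is not a seed and its blossom is compound. The tasks of a blossom are kept as a list of paths and vertices, each with a pointer to its next task and a token count. Shrinking therefore does not read the absorbed paths either.

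Outlets are computed only when a blossom is deleted from $H$, and then only one is needed. We follow the proof of Lemma~\ref{lem:shrink} down the history tree. A depth-first numbering of the tree tells which child contains a given vertex. At a node with set $S$, we compute one assignment (M1) or (M2), request one outlet from each child, and perform $O(\vol(S))$ operations on paths. If an outlet must avoid the colour of another, we compute the other first. Each node of the history is processed once, so this takes $m^{1+o(1)}$ time in total.

Finally, we visit a vertex when it becomes free. Within a phase, a vertex ceases to be free only through (R2), so there are $O(m)$ such visits. We have proved the following.

\begin{theorem}\label{th:main}
Given a graph with $m$ edges, no isolated vertices, and any set of coloured terminals, a maximum packing of vertex-disjoint $\cS$-paths can be found deterministically in $m^{1+o(1)}$ time.
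\end{theorem}

\begin{corollary}\label{cor:edge}
Given a connected graph with a terminal set $T$ and positive integer capacities of sum $F$, a maximum integral multiflow and a minimum cut-system can be found deterministically in $F^{1+o(1)}$ time. In particular, the $T$-path problem in a multigraph with $m$ edges can be solved in $m^{1+o(1)}$ time.
\end{corollary}
\begin{proof}
Replace each edge $e$ by $c(e)$ parallel edges, and create a vertex for each of them. For a terminal $t$, attach a leaf of colour $t$ to the vertex of each edge at $t$. For a non-terminal of degree $d$, take a Bene\v{s} network~\cite{Benes} with an even number $d'\ge d$ of inputs, where $d'=O(d)$. It has size $O(d\log 2d)$ and routes any bijection from inputs to outputs along vertex-disjoint paths. Join $d$ of its inputs to the vertices of the incident edges, and join its outputs in pairs. Any disjoint pairs of incident edges can then be connected by disjoint paths.

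Thus edge-disjoint $T$-paths give equally many disjoint $\cS$-paths in the new graph. Conversely, disjoint $\cS$-paths project to edge-disjoint walks between distinct terminals. The new graph has $O(F\log 2F)$ edges, and Theorem~\ref{th:main} applies. The search of~\cite{IY} then supplies the cut-system.
\end{proof}

\section{Concluding Remarks}\label{sec:concl}

We have shown that both of Mader's path packing problems can be solved deterministically in almost-linear time on all graphs. Slots, hubs and twins turn the colour constraints into a transportation problem, and tokens keep the search small even though parts of it are deleted and rebuilt.

For large capacities, the bound of Corollary~\ref{cor:edge} is only pseudo-polynomial. It therefore does not replace the algorithm of~\cite{XN} on trees or the strongly polynomial algorithm of~\cite{IY}. We leave open whether integral multiterminal flows with capacities up to $U$ can be computed in $m^{1+o(1)}\log 2U$ time. The corresponding question for packings of minimum total length also remains.

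\end{document}
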